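\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\R}{\mathbb{R}}
\newcommand{\e}{\varepsilon}
\newcommand{\om}{\omega}
\newcommand{\la}{\lambda}
\newcommand{\La}{\Lambda}
\newcommand{\De}{\Delta}
\newcommand{\p}{\partial}
\newcommand{\na}{\nabla}
\newcommand{\lec}{\lesssim}
\newcommand{\ti}{\tilde}
\newcommand{\LR}[1]{\langle #1\rangle}
\newcommand{\EQ}[1]{\begin{equation}\begin{split}#1\end{split}\end{equation}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Op}{Op}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}

\begin{document}

\title[Modified scattering for 2D Gross--Pitaevskii]
{Small energy modified scattering\\ for the 2D Gross--Pitaevskii equation\\ with radial symmetry}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
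Every radial solution of the 2D Gross--Pitaevskii equation with small energy is shown to approach a free wave in the energy norm, after a phase correction given explicitly by the initial data. We also characterize the data for which no correction is needed. The proof rests on a normal form and a radial Strichartz estimate, following the idea of \cite{GN,GNW}.
\end{abstract}

\maketitle

\section{Introduction}

We study the long time behavior of solutions to the 2D Gross--Pitaevskii equation
\EQ{\label{GP}
 i\p_t\psi+\De\psi=(|\psi|^2-1)\psi,\qquad \psi(0,x)=\psi_0(x),}
where $\psi:\R^{1+2}\to\mathbb C$. The flow commutes with rotations and conserves
\[
 E=\int_{\R^2}e\,dx,\qquad e:=|\na\psi|^2+\tfrac12(|\psi|^2-1)^2 .
\]
Our data are the radial functions $\psi_0\in H^1_{loc}$ with small $E$. They need not have a limit at spatial infinity, so we measure the solution by the gauge invariant unknown
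\[
 U:=\sqrt{2-\De}\,(|\psi|-1)-iD^{-1}\na\cdot\frac{\im(\bar\psi\na\psi)}{|\psi|},\qquad D:=\sqrt{-\De},
\]
where the quotient is $0$ if $\psi=0$. For such solutions $\|U\|_{L^2}^2\sim E$. The linearized equation is $i\p_tU=HU$, with $H:=D\sqrt{2-\De}$.

Equation \eqref{GP} models superfluids and defocusing optical media. G\'erard \cite{G} proved that it is globally well-posed in the energy space, with continuous dependence on the data, and that the property $\De\psi\in L^2$ persists. Gustafson, Nakanishi and Tsai proved small data scattering in dimensions $d\ge4$ \cite{GNT1}, and for weighted data in $d=3$ \cite{GNT3}. Guo, Hani and Nakanishi \cite{GHN} treated small data in the 3D energy space with radial symmetry or angular regularity. For $d=2$, dispersive solutions with prescribed localized final data were constructed in \cite{GNT2}. These two papers are the closest to ours. In the plane there are travelling waves of arbitrarily small energy \cite{BGS}, so small energy alone does not imply dispersion. Radial symmetry excludes those waves, but to our knowledge the asymptotic behavior in the radial energy space has remained open.

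We settle this problem for small energy. The starting point is the idea used by Guo, Nakanishi and Wang \cite{GNW} for the Klein--Gordon--Zakharov system, after \cite{GN}: remove quadratic terms by Shatah's normal form \cite{S}, and bound what is left by Strichartz estimates that hold only for radial functions. For $\pm t\ge1$ define
\EQ{\label{Theta}
 &\Theta(t,\xi):=\alpha(\xi)\int_1^{|t|}\im\frac{\p_r\psi_0}{\psi_0}\,dr\pm\beta(\xi)\int_1^{|t|}(|\psi_0|^2-1)\,dr,\\
 &\alpha(\xi):=\frac{\xi\sqrt{2+\xi^2}}{1+\xi^2},\qquad \beta(\xi):=\frac{\sqrt{\xi^2+3/2}}{1+\xi^2},}
where $r=|x|$. Our result is the following.

\begin{thm}\label{thm}
There is $\e>0$ such that the following holds for every radial $\psi_0$ with $E\le\e^2$.

(a) There are radial $U_\pm\in L^2(\R^2)$ with $\|U_\pm\|_{L^2}^2=E$ and
\[
 \|U(t)-e^{-itH-i\Theta(t,D)}U_\pm\|_{L^2}\to0\qquad(t\to\pm\infty).
\]

(b) In either time direction, $e^{itH}U(t)$ converges in $L^2$ if and only if both
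\[
 \lim_{r\to\infty}\psi_0(r)\qquad\text{and}\qquad\lim_{R\to\infty}\int_1^R(|\psi_0|^2-1)\,dr
\]
exist and are finite.
\end{thm}

Thus ordinary scattering holds if in addition $\int|x|^\delta e(0)\,dx$ is finite, of any size, for some $\delta>0$. It fails for $\psi_0=1+c(1+r^2)^{-1/2}/\log(2+r^2)$ with small $c>0$, although $\psi_0-1\in H^\infty$. We make no claim about large energy.

There are three difficulties. First, radial waves have amplitude $r^{-1/2}$, so even the cubic terms left by the normal form are borderline. The radial Strichartz estimate supplies the missing power of $r$. Second, frequencies of size $t^{-1/3}$ formally obey the cylindrical KdV equation (cf.\ \cite{KY}), for which the energy is scale invariant. We must show that no energy remains there. Third, frequencies of size $t^{-1}$ act on the others as a long range potential, which produces $\Theta$.

For these reasons we do not use a contraction mapping. We apply the normal form to frequency localized energies, as in \cite{CKSTT}, and to pairings with free waves. We also borrow Morawetz's multiplier method \cite{M}, Strichartz estimates on frequency dependent time intervals \cite{KT}, the incoming/outgoing argument of Enss \cite{En}, and phase modifiers in the spirit of Isozaki and Kitada \cite{IK}.

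\section{Transform of the equation}

In this section we rewrite \eqref{GP} as a quadratic system, localize it to annuli, and set up the normal form. Put
\[
 \LR\xi:=\sqrt{2+\xi^2},\qquad\om(\xi):=\xi\LR\xi,\qquad D_y:=-i\p_y,
\]
so that $\om'=2(1+\xi^2)\LR\xi^{-1}$ and $\om''=2\xi(3+\xi^2)\LR\xi^{-3}$. For dyadic $\mu$, the smooth Littlewood--Paley operators are $\Pi_\mu,\Pi_{\le\mu}$ on $\R^2$ and $P_\mu,P_{\le\mu}$ on $\R$, with the same radial symbols. A radial vector field is identified with its radial component, so $\dv=\p_r+1/r$. Implicit constants do not depend on $\e$.

For $l=0,1$ and $z\ge0$ the Bessel functions satisfy
\EQ{\label{Bessel}
 J_l(z)=\sum_\pm e^{\pm iz}j_{l,\pm}(z),\qquad|\p^aj_{l,\pm}(z)|\lec\LR z^{-1/2-a}.}
Hence radial functions and radial vector fields obey
\EQ{\label{radB}
 |\na^a\Pi_\mu f|\lec\mu^{1+a}\LR{\mu r}^{-1/2}\|\Pi_\mu f\|_2 .}

The identities below are derived for $\De\psi\in L^2$, and extend in weak form to finite energy by continuous dependence. Let $n:=|\psi|^2-1$ and $J:=\im(\bar\psi\psi_r)$. Then
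\EQ{\label{cons}
 n_t=-2\dv J,\qquad J_t=-\p_r\big(n+\tfrac12n^2-\tfrac12\De n\big)-2\dv|\psi_r|^2.}
The radial Sobolev inequality for $|\psi|-1$ gives $|n|\lec\e r^{-1/2}$ for $r\ge1$. In that region we write $\psi=\exp(p+i\theta)$, $u:=\theta_r$ and $q:=n-\De p$. Then $J=(1+n)u$ and
\EQ{\label{polar}
 p_t=-\dv u-2p_ru,\qquad\theta_t=-q+p_r^2-u^2.}

Fix a smooth $\chi$ with $\chi=0$ for $r\le1$ and $\chi=1$ for $r\ge2$. We extend $(q,u)$ from $r\ge2$ to the plane by
\[
 Z_1:=n-\De\big(\chi p+(1-\chi)n/2\big),\qquad Z_2:=\chi u+(1-\chi)J .
\]
Then $Z=(Z_1,Z_2)$ satisfies $\|Z\|_{H^{-2}}\lec\e$, and \eqref{cons}, \eqref{polar} give
\EQ{\label{eqZ}
 \p_tZ_1+(2-\De)\dv Z_2&=-2\dv(\chi nu)+2\De(\chi p_ru)+\mathcal R_1,\\
 \p_tZ_2+\p_rZ_1&=\p_r\big(\chi(p_r^2-u^2)\big)+\mathcal R_2.}
Since $|p-n/2|+|u-J|\lec e$ for $r\ge1$, each $\mathcal R_j$ is a sum of derivatives of order at most two of functions bounded by $Ce1_{r\le2}$. Both annihilate constants, because $\mathcal R_1$ is a Laplacian and $\mathcal R_2$ is an odd vector field. Therefore
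\EQ{\label{Rem}
 |\LR{\mathcal R_j,g}|\lec\|\na g\|_{C^1(r\le2)}\int_{r\le2}e\,dx.}

Next we localize. Given a real $\phi\in C_c^\infty(0,\infty)$ and a large $R$, let $\phi_R=\phi(y/R)$, and regard $y=r$ as a variable on $\R$. Define
\[
 v_\pm:=\LR{D_y}^{-1}(\phi_Rq)\pm\phi_Ru,\qquad
 \ti p:=\tfrac12\LR{D_y}^{-1}(v_++v_-),\qquad\ti u:=\tfrac12(v_+-v_-),
\]
and $v=(v_+,v_-)$. With $C$ large depending on $\phi$, put
\[
 h(t)^2:=\int_{R/C}^{CR}e\,dr,\qquad
 \sigma(t):=\sup_{\substack{R/C\le r\le CR\\|r-r'|\le1}}\big(|p(r)|+|\theta(r)-\theta(r')|\big).
\]
Then $\|v\|_2\lec h$ and $h+\sigma\lec\e R^{-1/2}$. From \eqref{eqZ},
\EQ{\label{eqv}
 &(\p_t\pm i\om(D_y))v_\pm=\p_yN_\pm+F_\pm,\\
 &N_\pm:=2\LR{D_y}^{-1}\big(\p_y(\phi_Rp_ru)-\phi_Rnu\big)\pm\phi_R(p_r^2-u^2),}
where $F_\pm$ collects the terms containing $1/r$ or a derivative of $\phi_R$. Thus
\EQ{\label{NF}
 \|P_\nu N_\pm\|_1\lec h^2,\qquad\|P_\nu F_\pm\|_2\lec\LR\nu h/R.}
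Since $\phi_Rq-\LR{D_y}^2(\phi_Rp)=\phi_R(n-2p)+O_{L^2}(h/R)$, we also have
\EQ{\label{lin}
 &\|\phi_Rn-2\ti p\|_2+\|\phi_Rp_r-\ti p_y\|_2\lec(\sigma+R^{-1})h,\\
 &\|\phi_Rp-\ti p\|_\infty\lec R^{-1/2}h.}

The following lemma compares Fourier multipliers in one and two dimensions.

\begin{lem}\label{lem:21}
(a) Let $k$ be a radial Schwartz function on $\R^2$ and $M(\xi)=\hat k(\xi/\la)$. Write the action of $M$ on radial functions, or on radial vector fields, as $\int_0^\infty\kappa(r,r')f(r')dr'$. Let $k^1$ be the kernel of $M(D_y)$ on $\R$. For $r\sim r'\sim R\ge1/\la$,
\[
 |\p_r^a\p_{r'}^b(\kappa(r,r')-k^1(r-r'))|\lec R^{-1}\la^{a+b}\LR{\la(r-r')}^{-10}.
\]

(b) Let $\chi_*$ be supported in $y\gtrsim R$, with $\p^a\chi_*=O(R^{-a})$. For $R^{-1}\le L\le L'\le1$,
\[
 \|P_{\le L}(\chi_*y^{1/2}Z)\|_{L^2(\R)}\lec\|\Pi_{\le L'}Z\|_{L^2(\R^2)}+(L/L')^2.
\]
\end{lem}

\begin{proof}
(a) We may scale to $\la=1$. With $l=0$ for functions and $l=1$ for vector fields,
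\[
 \kappa(r,r')=r'\int_{-\pi}^\pi k(r-r'\cos\tau,r'\sin\tau)\cos^l\tau\,d\tau,\qquad k^1(y)=\int k(y,s)\,ds.
\]
The range $|\tau|\ge\pi/4$ contributes $O(R^{-N})$ for all $N$. Elsewhere substitute $s=r'\sin\tau$. The integrand becomes $k(r-r'+O(s^2/R),s)(1+O(s^2/R^2))$, and Taylor's formula gives the claim, also after differentiation.

(b) Write $Z=\Pi_{\le L'}Z+\De Z'$ with $\|Z'\|_2\lec L'^{-2}$. On either component, $y^{1/2}\De y^{-1/2}=\p_y^2+cy^{-2}$. So the second term contributes $O(L^2\|Z'\|_2)$.
\end{proof}

We turn to the resonances. On the plane $\xi_1+\xi_2+\xi_3=0$ let
\[
 \La_m(f_1,f_2,f_3):=\int m(\xi)\hat f_1(\xi_1)\hat f_2(\xi_2)\hat f_3(\xi_3)\,d\xi_1d\xi_2,\qquad
 \Phi_\iota:=\sum_{j=1}^3\iota_j\om(\xi_j),
\]
where $\iota\in\{\pm\}^3$. Put $\mu=\min|\xi_j|$ and $\nu=\max|\xi_j|$. When stating symbol bounds we relabel the indices so that $|\xi_1|=\mu$, and use $(\xi_1,\xi_2)$ as coordinates. For $\la\ge0$, the notation $m=O_\la(w)$ means
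\[
 |\p_1^a\p_2^bm|\lec_{a,b}w\,(\la+\mu)^{-a}(\la+\nu)^{-b}\qquad\text{for all }a,b.
\]
On a dyadic block $|\xi_j|\sim\nu_j$, a symbol $O_0(w)$ has a kernel of $L^1$ norm $O(w)$. Thus $\La_m$ obeys H\"older's inequality there with constant $Cw$.

\begin{lem}\label{lem:res}
We have $1/\Phi_\iota=O_0(1/w)$, where
\[
 w=\begin{cases}\mu\nu^2/\LR\nu&(\iota_1=\iota_2=\iota_3),\\ \mu\LR\nu&(\iota_1\ne\iota_2=\iota_3),\\ \nu\LR\nu&(\iota_2\ne\iota_3).\end{cases}
\]
\end{lem}

\begin{proof}
Let $\Phi_*=\sum\om(\xi_j)$. For $a,b>0$,
\[
 \om(a+b)-\om(a)-\om(b)=\int_0^a\!\!\int_0^b\om''(s+s')\,ds'ds\sim\frac{ab(a+b)}{\LR{a+b}}.
\]
So $|\Phi_*|\sim\mu\nu^2/\LR\nu$, and $\Phi_*$ has the sign of the frequency of largest modulus. With $\om_*=\om-\sqrt2\xi$ we have $|\p^a\om_*|\lec|\xi|^{3-a}/\LR\xi$ and
\[
 \Phi_*=\om_*(\xi_1)-\xi_1\int_0^1\om_*'(\xi_2+\tau\xi_1)\,d\tau=O_0(\mu\nu^2/\LR\nu).
\]
This proves the first case. If $\iota_j$ differs from the other two signs, then $\pm\Phi_\iota=\Phi_*-2\om(\xi_j)$. Its modulus is $\sum_i|\om(\xi_i)|$ if $|\xi_j|=\nu$, and $|\Phi_*|+2|\om(\xi_j)|$ otherwise. In both cases $|\Phi_\iota|\sim w$ and $\Phi_\iota=O_0(w)$.
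\end{proof}

Consider a cubic form $\La(v)=\sum_\iota\La_{m_\iota}(v_{\iota_1},v_{\iota_2},v_{\iota_3})$, bounded on $L^2$, whose symbols have been symmetrized in the pairs $(\xi_j,\iota_j)$. For $0<\la\le1$ we call it \emph{$\la$-admissible} if the $m_\iota$ are smooth and odd, and
\[
 m_\iota=O_\la(\la),\qquad m_\iota=O_\la(\la/\LR\nu)\ \text{ where }\iota_2=\iota_3.
\]

\begin{lem}\label{lem:div}
For a $\la$-admissible form, $m_\iota/\Phi_\iota=O_0((\la+\nu)^{-2})$.
\end{lem}

\begin{proof}
Since $m_\iota(0)=0$, we have $m_\iota=O_0(\la\nu/(\la+\nu))$. By Lemma \ref{lem:res} this suffices if $\iota_2\ne\iota_3$.

If $\iota_2=\iota_3$, symmetry and oddness give $m_\iota(0,\xi,-\xi)=0$. Hence $m_\iota=O_0(\mu/\LR\nu)$, which suffices unless $\nu\le\la$ and all signs agree. In that case $m_\iota$ vanishes on the three lines $\xi_j=0$, so $m_\iota=\xi_1\xi_2\xi_3\,O_\la(\la^{-2})$.
\end{proof}

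The normal form is the following identity, always used on a dyadic block. If $(\p_t+i\iota_j\om(D_y))f_j=g_j$ and $b=m/\Phi_\iota$, then
\EQ{\label{normal}
 i\La_m(f_1,f_2,f_3)=&-\p_t\La_b(f_1,f_2,f_3)+\La_b(g_1,f_2,f_3)\\
 &+\La_b(f_1,g_2,f_3)+\La_b(f_1,f_2,g_3).}

We also need a cancellation at high frequency. The symbols of $\ti p,\ti p_y,\ti u$ on $v_\iota$ are $1/(2\LR\xi)$, $i\xi/(2\LR\xi)$ and $\iota/2$, and $\xi/\LR\xi=\operatorname{sgn}\xi+O(\xi^{-2})$. This gives:
\begin{itemize}
\item[(N)] For two waves with the same $\iota$ and frequencies of opposite signs and size $\nu\ge1$, the symmetrized symbols of $\ti p\ti u$, $\ti p_y\ti u$ and $\ti p_y^2-\ti u^2$ are $O(\nu^{-1})$. Each derivative gains a further $\nu^{-1}$.
\end{itemize}

\section{Strichartz estimates and nonlinear estimates}

We first prove two space-time bounds for the nonlinear solution. Time norms are taken over $(0,\infty)$ unless stated otherwise.

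\begin{lem}\label{lem:Mor}
If $\e$ is small, then
\begin{align}
 &\sup_{R\ge1}\frac1R\int_0^\infty\!\!\int_{r\le R}e\,dxdt\lec\e^2,\label{M1}\\
 &\int_1^\infty\!\!\int_{r\le t/2}e\,dx\,\frac{dt}t<\infty,\label{M2}\\
 &\lim_{R\to\infty}\frac1R\int_{8R}^\infty\!\int_{r\le R}e\,dxdt=0.\label{M3}
\end{align}
In particular $\|h\|_{L^2_t}\lec\e$.
\end{lem}

\begin{proof}
We use one multiplier near the origin, where $\psi$ may vanish, and another outside. Let $s\ge1$ and let $I$ be a bounded interval.

(1) Put $e_1=\int_{r\le s}e\,dx$ and $e_2=\int_{s\le r\le2s}e\,dx$. Let $\vartheta(t)$ be a smooth average of $\theta$ over $s<r<2s$. By \eqref{polar}, $|\dot\vartheta|\lec s^{-1}e_2^{1/2}$. The function $\zeta=\zeta_1+i\zeta_2:=\exp(-i\vartheta)\psi-1$ solves
\[
 i\zeta_t+\De\zeta=f:=2\zeta_1+\dot\vartheta+|\zeta|^2+(n+\dot\vartheta)\zeta .
\]
Poincar\'e's inequality gives $\|\zeta\|_{L^2(s<r<2s)}\lec se_2^{1/2}$ and $\|\zeta\|_{H^1(r<2s)}\le C_s(e_1+e_2)^{1/2}$. By Sobolev embedding, the last two terms of $f$, and $n-2\zeta_1$, are at most $C_s\e(e_1+e_2)^{1/2}$ in $L^2(r<2s)$.

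With $\chi_s=1-\chi(r/s)$ and $a=r\chi_s$ we have
\begin{align*}
 \p_t\!\int a\im(\bar\zeta\zeta_r)&=\int2a'|\zeta_r|^2-\tfrac12(\De\dv a)|\zeta|^2+\re\big(\bar f(2a\zeta_r+\zeta\dv a)\big),\\
 -\p_t\!\int\chi_s\zeta_1\zeta_2&=\int\chi_s\big(|\na\zeta_1|^2-|\na\zeta_2|^2+\re(f\zeta)\big)-\tfrac12(\De\chi_s)\re\zeta^2 .
\end{align*}
The term $2\zeta_1$ of $f$ contributes nothing to the first line, and $\dot\vartheta$ contributes $-\dot\vartheta\int\zeta_1\dv a$. So the two right sides add up to
\[
 \int\chi_s\big(3|\na\zeta_1|^2+|\na\zeta_2|^2+2\zeta_1^2\big)+O\big(e_2+(e_1e_2)^{1/2}+C_s\e(e_1+e_2)\big).
\]
For $\e$ small depending on $s$ we conclude, with $C$ independent of $s$, that
\EQ{\label{inner}
 \int_Ie_1\,dt\le C_s\e^2+C\int_Ie_2\,dt.}

(2) Let $\ell(r)=r^{-1}\int_0^rn(r')r'dr'$. Then $\dv\ell=n$, $\ell_t=-2J$ and $|\ell|\lec\e$. By Hardy's inequality, $\ti e:=e+\ell^2/r^2$ satisfies $\int_{r\le R}\ti e\lec\int_{r\le R}e$ for all $R$. For a weight $a(r)$ supported in $r\ge1$ and $b=a/r$, equations \eqref{cons}, \eqref{polar} and $nu=J-u$ give
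\begin{align*}
 \p_t\!\int anu&=\int2a'|\psi_r|^2+(a'+b)(\tfrac12n^2+p_r^2-u^2)+(p-\tfrac n2)\De(a'+b),\\
 \p_t\!\int b\ell J&=\int-2bJ^2+(bn+b'\ell)(n+\tfrac12n^2)+\tfrac12(bn+b'\ell)_rn_r+2(b\ell)_r|\psi_r|^2 .
\end{align*}
In the derivative of $\mathcal M:=\int a(nu-\ell J/(2r))\,dx$, the quadratic terms with coefficient $b$ cancel. Moreover, integration by parts gives
\[
 \int\tfrac12a'n^2-\tfrac12b'\ell n=\int\frac{a'}2\Big(n-\frac\ell{2r}\Big)^2+\frac38(2b-a')\frac{\ell^2}{r^2}.
\]
Thus $\p_t\mathcal M$ is the integral of
\EQ{\label{pos}
 a'\Big[3p_r^2+u^2+\frac12\Big(n-\frac\ell{2r}\Big)^2\Big]+\frac38(2b-a')\frac{\ell^2}{r^2},}
of the terms $(p-\frac n2)\De(a'+b)-\frac14(b'n+(b'\ell)_r)n_r$, and of an error $O(\e r^{-1/2}(|a'|+|b|)e)$.

Let $A$ be smooth and concave, with $A(r)=r$ on $[0,1]$ and $A$ constant on $[2,\infty)$. Take $a=\chi(r/s)A(r/\rho(t))$, where $\rho\ge2s$ and $|\dot\rho|\le1/2$, and call the functional $\mathcal M_\rho$. Then $|\mathcal M_\rho|\lec\e^2$.

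For $r\ge2s$ we have $b\ge a'\ge|a_t|$. So the quadratic part of the additional term due to $a_t$ is at most $2^{-1/2}$ times \eqref{pos}. On $2s\le r\le\rho$, both $a'$ and $b$ equal $1/\rho$. Hence
\EQ{\label{outer}
 \p_t\mathcal M_\rho\ge\frac c\rho\int_{2s\le r\le\rho}e-\frac C\rho\int_{s\le r\le2s}\ti e-C\int_{r\ge\rho}r^{-3/2}\ti e.}

(3) Let $X=\sup_{R\ge2^N}R^{-1}\int_I\int_{r\le R}e<\infty$. Combine \eqref{inner} with \eqref{outer} for $\rho=R$, and average over $s=1,2,\dots,2^{N-1}$. The annuli are disjoint, so
\[
 X\le C_N\e^2+C(N^{-1}+2^{-N/2})X.
\]
Choosing first $N$ large and then $\e$ small proves \eqref{M1}.

Now take $s=1$. The negative terms in \eqref{outer} are integrable in time by \eqref{M1}. The choice $\rho=t/2$ gives \eqref{M2}, and the choice $\rho=t/4$ shows that $\mathcal M_{t/4}(t)$ converges as $t\to\infty$. For $t\ge4R$,
\[
 |\mathcal M_R(t)-\mathcal M_{t/4}(t)|\lec\int_{r\le t/2}e\,dx .
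\]
By \eqref{M2}, the right side is $o(1)$ as $R\to\infty$ at some $t_1\in[4R,8R]$, and tends to zero along a sequence $t_2\to\infty$. Integrating \eqref{outer} with $\rho=R$ from $t_1$ to $t_2$ gives \eqref{M3}.
\end{proof}

The next lemma is a nonlinear counterpart of the $L^2_tL^\infty_{|x|\sim R}$ bounds in the proof of \cite[Lemma 3.1]{GNW}. As there, dispersion in the radial variable yields a negative power of $R$.

\begin{lem}\label{lem:Str}
Let $\gamma_\nu=(\nu^3\LR\nu^{-2}R)^{-1/8}$. Then
\[
 \|P_\nu v\|_{L^2_tL^\infty_y}\lec\nu^{1/2}\gamma_\nu\|P_\nu v\|_{L^2_{t,y}}^{3/4},\qquad\|\sigma\|_{L^2_t}\lec R^{-1/8}.
\]
\end{lem}

\begin{proof}
If $\nu^3R\le1$, the first bound follows from Bernstein's inequality. Let $\nu^3R\ge1$. Van der Corput's lemma and the $TT^*$ argument give
\EQ{\label{1D}
 \|e^{it\om(D_y)}P_\nu g\|_{L^4_tL^\infty_y}\lec(\LR\nu/\nu)^{1/4}\|P_\nu g\|_2.}
Let $f$ be the right side of \eqref{eqv}. By \eqref{NF} and \eqref{M1}, $\|P_\nu f\|_{L^2_{t,y}}\lec\nu^{3/2}R^{-1/2}$. On an interval of length $\tau$, start Duhamel's formula where $\|P_\nu v\|_2$ is minimal, and apply \eqref{1D} and H\"older's inequality. Square summation over consecutive intervals yields
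\[
 \|P_\nu v\|_{L^2L^\infty}\lec(\LR\nu/\nu)^{1/4}\big(\tau^{-1/4}\|P_\nu v\|_{L^2_{t,y}}+\tau^{3/4}\|P_\nu f\|_{L^2_{t,y}}\big).
\]
Optimizing in $\tau$ gives the first bound.

For the second, use a larger cutoff equal to one on the set defining $\sigma$. By \eqref{lin}, the corresponding $v$ and $h$ satisfy $\sigma\lec\sum_\nu\LR\nu^{-1}\|P_\nu v\|_\infty+R^{-1/2}h$.
\end{proof}

\subsection{Trilinear terms}
We now combine the normal form with the Strichartz estimate.

\begin{lem}\label{lem:tri}
Let $\La$ be $\la$-admissible, $\la\le L\le1$, and
\[
 c=\|P_{\le2L}v\|_{L^2_{t,y}}+R^{1/2}\|P_{\le2L}v\|_{L^\infty L^2}.
\]
Uniformly in $T>0$,
\begin{align}
 R\Big|\int_0^T\La(P_{\le L}v)\,dt\Big|&\lec\e^2c^{7/4}(\la^3R)^{-1/8}+c^2(\la^3R)^{-1/2},\label{T1}\\
 R\Big|\int_0^T\La(v)-\La(P_{\le L}v)\,dt\Big|&\lec(L^3R)^{-1/8}+(L^3R)^{-1/2}.\label{T2}
\end{align}
\end{lem}

\begin{proof}
Apply \eqref{normal} on a block with smallest frequency $\mu$ and largest frequency $\nu\le L$. By Lemma \ref{lem:div}, every term carries the factor $(\la+\nu)^{-2}$, which we omit for the moment.

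By Bernstein's inequality on the lowest frequency, the boundary terms and the terms with $F_\pm$ are $O(\mu^{1/2}\LR\nu R^{-3/2}c^2)$.

In a term with $\p_yN_\pm$, put that factor in $L^\infty L^1$ by \eqref{NF}, and the other two in $L^2L^\infty$. One of those two has frequency $\sim\nu$. Use Lemma \ref{lem:Str} for it, and Bernstein's inequality for the other. The result is $O(\e^2R^{-1}\mu^{1/2}\nu^{3/2}\gamma_\nu c^{7/4})$.

After summing over $\mu\le\nu$, the left side of \eqref{T1} is bounded by
\[
 \sum_\nu(\la+\nu)^{-2}\big(\e^2c^{7/4}\nu^2\gamma_\nu+c^2\nu^{1/2}\LR\nu R^{-1/2}\big),
\]
which gives \eqref{T1}. For \eqref{T2}, replace $c$ by $C\e$ and sum over $\nu>L$.
\end{proof}

In the next two subsections we fix $\phi\in C_c^\infty(1/2,2)$ such that $\sum_{R\in2^{\mathbb Z}}R\phi_R^3(r)=r$. This splits the measure $r\,dr$ into pieces indexed by $R$. We also fix a radial $k\ge0$ in $C_c^\infty(|x|<1)$ with $\hat k\ge0$ and $\hat k(0)=1$.

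\subsection{High frequencies}

\begin{lem}\label{lem:high}
$\lim_{K\to\infty}\sup_{t\ge0}\|\Pi_{>K}\na\psi(t)\|_2=0$.
\end{lem}

\begin{proof}
Let $w=\na\psi$, $M=\hat k(D/K)$ with $K\ge2$ dyadic, and
\[
 E_K=\LR{Mw,w}+\tfrac12\LR{Mn,n}.
\]
Then $E_K(0)\to E$ and $E-E_K(t)\gtrsim\|\Pi_{>CK}w(t)\|_2^2$. So it suffices to show that $\liminf_K\sup_t|E_K(t)-E_K(0)|=0$.

Let $k_K$ be the kernel of $M$, and let a prime denote evaluation at $x'$. From $iw_t+\De w=nw+\psi\na n$ and \eqref{cons} we get $\p_tE_K=\iint k_K(x-x')S\,dx'dx$, where
\[
 S=(n-n')\im(w\cdot\bar w')+2\na n\cdot\im\big((\bar\psi'-\bar\psi)w'\big).
\]

Consider first a fixed ball $r\le R_1$. Radial symmetry gives $|\psi-\psi'|\lec|\log(r/r')|^{1/2}$ and $|\psi|\lec1+(\log_+(1/r))^{1/2}$. Moreover
\[
 |S|\lec(|\psi|+|\psi'|)\,|\psi-\psi'|\,\big((r/r')^{1/2}|w|^2+(r'/r)^{1/2}|w'|^2\big).
\]
In each term, integrate in the variable on which $w$ is not evaluated. The contribution of the ball is then at most
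\[
 C(\log K)^{1/2}\int_{r\le R_1+1}\min\big(Kr,(Kr)^{-1}\big)^{1/4}e\,dx .
\]
Without the logarithm, its time integral is summable in $K$ by \eqref{M1}. Since $\sum_K(\log K)^{-1/2}=\infty$, the time integral of this contribution tends to zero along a sequence $K\to\infty$.

It remains to bound the time integral of the piece with large index $R$ by $CR^{-1/8}$, uniformly in $K$. With $z=p+i\theta$ and $|r-r'|\le1$, the radial version of $S$ is
\[
 2(p-p')\im(z_r\bar z_r')+4p_r\im\big((\bar z'-\bar z)z_r'\big)+O\big(\sigma h(|w|^2+|w'|^2)\big).
\]
Write the differences as integrals of $z_r$. Replace $\kappa$ by $k^1$ using Lemma \ref{lem:21}, put one cutoff $\phi_R$ on each factor, and use \eqref{lin}. The piece becomes $R\La(v)+O((R\sigma+1)h^3)$. By Lemma \ref{lem:Str}, the error has time integral $O(R^{-1/8})$.

The form $\La$ is a sum of terms with two factors $\ti p_y$ and one factor $\ti u$. Up to constants and permutations, their symbols are $(M(\xi_1)-M(\xi_2))/\xi_3$. These are odd, and they are $O_1(\LR\nu^{-1})$ because $|\p^aM|\lec\LR\xi^{-a}$ uniformly in $K$. Hence $\La$ is $1$-admissible, and Lemma \ref{lem:tri} applies with $\la=L=1$.
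\end{proof}

\subsection{Low frequencies}

\begin{lem}\label{lem:low}
If $\e$ is small, then $\eta:=\lim_{\la\to0}\sup_{t\ge0}\|\Pi_{\le\la}Z(t)\|_2=0$.
\end{lem}

\begin{proof}
We have $\eta\lec\e$. Suppose that $\eta>0$. Let $M=\hat k(D/\la)$ with $\la=2^{-4j}\to0$, and
\[
 \mathcal E_\la=\tfrac12\LR{MZ_1,Z_1}+\tfrac12\LR{(2-\De)MZ_2,Z_2}.
\]
Then $\mathcal E_\la(0)\to0$ and $\sup_t\mathcal E_\la\gtrsim\eta^2$. Apart from the terms with $\mathcal R_j$, equation \eqref{eqZ} shows that $\p_t\mathcal E_\la$ is the integral of
\[
 \chi\big[2nu\,\p_rMZ_1+2p_ru\,\De MZ_1-(p_r^2-u^2)\dv(2-\De)MZ_2\big].
\]
By \eqref{radB}, $|\na^aMZ|\lec\la^{3/2}\LR r^{-1/2}$ for $a\ge1$. So by \eqref{Rem} and \eqref{M1}, the terms $\mathcal R_j$ and the pieces with $R\le\la^{-2}$ have time integral $O(\la^{1/2})$.

For $R>\la^{-2}$, Lemma \ref{lem:21}(a) and \eqref{lin} turn the piece with index $R$ into
\[
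 2\pi R\La(v)+O\big(\la^{1/2}(R\sigma+1)h^3\big),
\]
where, with $\ti M=\LR{D_y}^2M(D_y)$,
\[
 \La(v)=\int4\ti p\ti u\,\p_y\ti M\ti p+2\ti p_y\ti u\,\p_y^2\ti M\ti p-(\ti p_y^2-\ti u^2)\p_y\ti M\ti u\,dy .
\]
The errors contribute $O(\la^{1/2})$ in total.

The symbols of $\La$ are smooth, odd and $O_\la(\la)$. The extra factor $\LR\nu^{-1}$ needed for admissibility comes from the decay of $\ti M$ if it acts on a frequency $\sim\nu$, and from (N) otherwise. So $\La$ is $\la$-admissible.

Take $L=\la^{1/2}$ in Lemma \ref{lem:tri}. The sum of \eqref{T2} over $R>\la^{-2}$ is $O(\la^{1/16})$. Next we bound $c$. Lemma \ref{lem:21}(b), with $L'=\la^{1/4}$, gives
\[
 R^{1/2}\|P_{\le2L}v\|_{L^\infty L^2}\lec\eta+o(1).
\]
Using this for $t\le CR$, and \eqref{M3} for $t\ge CR$, we obtain $c\lec\eta$ for all $R>\la^{-2}$, once $\la$ is small. Besides \eqref{T1}, Bernstein's inequality gives directly
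\[
 R\int_0^\infty|\La(P_{\le L}v)|\,dt\lec(\la^3R)^{1/2}c^3.
\]
Use this when $\la^3R\le X:=\e\eta^{-2}$, and \eqref{T1} otherwise. Summing over $R$ and letting $\la\to0$, we find
\[
 \eta^2\lec X^{1/2}\eta^3+\e^2\eta^{7/4}X^{-1/8}+\eta^2X^{-1/2}\lec\e^{1/2}\eta^2 .
\]
This is impossible for small $\e$.
\end{proof}

\subsection{Long range terms}
Fix $C_0\ge1$, and let $\xi$ range over a compact interval in $(0,\infty)$. Constants in this subsection may depend on both. Let $\mu_0$ be the largest dyadic number not exceeding $R^{-2/5}$, and set
\[
 W[Z](y,\xi):=\xi\LR\xi^{-1}Z_1(y)+2\xi Z_2(y).
\]

\begin{lem}\label{lem:phase}
There are real functions $\Psi_R(t,y,\xi)$ such that for $|t|\lec R$ and $y\sim R$, as $R\to\infty$,
\begin{gather}
 \Psi_R=\Theta(R,\xi)+o(1),\qquad\Psi_{2R}-\Psi_R=O(R^{-3/10}),\label{P1}\\
 \p_y^j\Psi_R=O(\mu_0^{j-1/2}R^{-1/2})\quad(j\ge1),\label{P2}\\
 (\p_t+\om'(\xi)\p_y)\Psi_R=W[\Pi_{\le\mu_0}Z]+O(R^{-11/10}).\label{P3}
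\end{gather}
These estimates also hold after any number of derivatives in $\xi$.
\end{lem}

\begin{proof}
Let $Z^\mu=\Pi_\mu Z$ and $c_\mu=\|Z^\mu(0)\|_2$ for $\mu\le1$. Then $c_\mu\to0$ as $\mu\to0$. Let $\mathcal AZ=(-2\dv Z_2,-\p_rZ_1)$ be the acoustic generator. By \eqref{eqZ}, \eqref{Rem} and Bernstein's inequality,
\EQ{\label{ac}
 \|(\p_t-\mathcal A)Z^\mu\|_2\lec\mu^2 .}
With $V=\om'(\xi)>\sqrt2$, define
\[
 \mathcal TZ^\mu(y,\xi):=-\int_0^\infty W[e^{s\mathcal A}Z^\mu](y+Vs,\xi)\,ds .
\]
By \eqref{Bessel} and integration by parts, $\int_0^\infty e^{i\tau s}J_l(z+s)\,ds$ and all its derivatives are $O(\LR z^{-1/2})$, locally uniformly in $|\tau|<1$. Use this in the Fourier--Bessel representation of $Z^\mu$, with $\tau=\pm\sqrt2/V$. We get
\EQ{\label{Tbd}
 &|\p_y^a\p_\xi^b\mathcal TZ^\mu|\lec\mu^a\LR{\mu y}^{-1/2}\|Z^\mu\|_2,\\
 &\mathcal T\mathcal AZ^\mu+V\p_y\mathcal TZ^\mu=W[Z^\mu].}
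The case $\tau=0$ gives, for radial $f$ and all $\mu$,
\EQ{\label{tail}
 \Big|\int_y^\infty\Pi_\mu f\,dr\Big|\lec\LR{\mu y}^{-1/2}\|\Pi_\mu f\|_2 .}

We compute $\mathcal T$ at $y=0$. Write $e^{s\mathcal A}Z^\mu=(-\varphi_s,\varphi_r)$, where $\varphi_{ss}=2\De\varphi$. Since $\int_0^\infty e^{i\tau s}J_0(s)\,ds=(1-\tau^2)^{-1/2}$, we have
\[
 -\int_0^\infty\varphi_s(s,Vs)\,ds=(V^2-2)^{-1/2}\int_0^\infty Z_1^\mu\,dr .
\]
Also $\int_0^\infty(\varphi_s+V\varphi_r)(s,Vs)\,ds=-\varphi(0,0)=\int_0^\infty Z_2^\mu\,dr$. The functions in \eqref{Theta} are
\[
 \alpha=2\xi/V,\qquad\beta=(2\xi/V+\xi/\LR\xi)(V^2-2)^{-1/2}.
\]
Therefore
\EQ{\label{T0}
 -\mathcal TZ^\mu(0,\xi)=\alpha(\xi)\int_0^\infty Z_2^\mu\,dr+\beta(\xi)\int_0^\infty Z_1^\mu\,dr.}

For radial $f\in L^2$, the difference
\[
 \sum_{1/R<\mu\le1}\int_0^\infty\Pi_\mu f\,dr-\int_1^Rf\,dr
\]
converges as $R\to\infty$. This follows from \eqref{tail} for $\mu>1/R$, and from \eqref{radB} for $\mu\le1/R$. At $t=0$, the dyadic pieces of $Z$ and of $(n,1_{r\ge1}u)$ differ by $O_{L^2}(\mu)$ for $\mu\le1$. Hence the sum of \eqref{T0} over $1/R<\mu\le1$, at $t=0$, equals $\Theta(R,\xi)+\Theta_*(\xi)+o(1)$. Here $\Theta_*$ is a fixed linear combination of $\alpha$ and $\beta$.

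Now set
\[
 \Psi_R:=\sum_{\mu\le1}\Big(1_{\mu\le\mu_0}[\mathcal TZ^\mu(t)](y,\xi)-[\mathcal TZ^\mu(0)](0,\xi)\Big)-\Theta_*(\xi).
\]
By \eqref{ac} and \eqref{Tbd}, a summand with $\mu\le1/R$ is $O(\mu Rc_\mu+\mu^2R)$. For $1/R<\mu\le\mu_0$, its first term is $O((\mu R)^{-1/2}(c_\mu+\mu^2R))$. Both bounds sum to $o(1)$, which proves the first part of \eqref{P1}.

The other claims follow from \eqref{ac} and \eqref{Tbd}, since $(\mu_0R)^{-1/2}\sim R^{-3/10}$ and $\mu_0^{3/2}R^{-1/2}\sim R^{-11/10}$.
\end{proof}

To split the energy into outgoing and incoming parts, extend
\[
 (a_1,a_2,a_3):=y^{1/2}\big(n/\sqrt2,\ \p_r|\psi|,\ J/|\psi|\big)
\]
by zero to $y<0$, and put
\[
 f_\pm:=\LR{D_y}^{-1}(\sqrt2a_1-\p_ya_2)\pm a_3,\qquad f_0:=\sqrt2\LR{D_y}^{-1}(\p_ya_1-\sqrt2a_2).
\]
These functions are real, and Plancherel's theorem gives
\EQ{\label{split}
 \|f_+\|_2^2+\|f_-\|_2^2+\|f_0\|_2^2=2\sum_j\|a_j\|_2^2=E/\pi.}
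For $\chi_*$ as in Lemma \ref{lem:21}(b),
\EQ{\label{fv}
 \chi_*f_\pm=\LR{D_y}^{-1}(\chi_*y^{1/2}q)\pm\chi_*y^{1/2}u+O_{L^2}(R^{-1/2}).}
We write $\Op(a)g=(2\pi)^{-1}\int e^{iy\xi}a(y,\xi)\hat g(\xi)\,d\xi$.

\begin{lem}\label{lem:pair}
Let $I\subset[-C_0R,C_0R]$ be an interval. Let $g(t)=e^{-it\om(D_y)}g_0$, where $\|g_0\|_2\le1$ and $\hat g_0$ is supported in a fixed compact subset of $(0,\infty)$. Assume that for every $N$,
\EQ{\label{conc}
 |g(t,y)|\lec_N(R+|y|)^{-N}\qquad(t\in I,\ y\notin[R/C_0,C_0R]).}
Put $G_R=\Op(e^{-i\Psi_R})g$, cut off smoothly to $y\sim R$. Then $\LR{f_+(t),G_R(t)}$ varies by $O(R^{-1/20})$ on $I$. Moreover, in $L^2$,
\EQ{\label{GR}
 G_R=e^{-i\Theta(R,D_y)}g+o(1),\qquad G_{2R}=G_R+O(R^{-3/10}).}
\end{lem}

\begin{proof}
(1) Write $G=G_R=\Op(a)\ti g$, where $a=e^{-i(\Psi_R-\Theta(R,\xi))}$ and $\ti g=e^{-i\Theta(R,D_y)}g$ is a free wave. We have $\p_\xi^b\Theta(R,\xi)=O(\log R)$. Together with \eqref{conc} and \eqref{P2}, this shows that $G$ is localized to $y\sim R$ and to frequencies $\sim1$, up to errors $O(R^{-N})$. We ignore these errors and the corresponding cutoffs.

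On our frequency interval, a symbol whose $\xi$-derivatives are $O(A)$ has kernel $O(A\LR{y-y'}^{-2})$. With \eqref{P1} and \eqref{1D}, this proves \eqref{GR} and
\EQ{\label{Gbd}
 \|G\|_2\lec1,\qquad\int_I\|G\|_\infty\,dt\lec R^{3/4}.}
By \eqref{P2}, both $\p_y^2a$ and $W[\Pi_{\le\mu_0}Z]\,\p_ya$ are $O(R^{-11/10})$. Hence Taylor's formula for the Fourier multipliers, and \eqref{P3}, give
\EQ{\label{eqG}
 (\p_t+i\om(D_y))G=-i\mathcal WG+O_{L^2}(R^{-11/10}),}
where $\mathcal W:=\Op(W[\Pi_{\le\mu_0}Z])$. Note that $\|\mathcal WG\|_2\lec R^{-1/2}\|G\|_\infty$.

(2) Choose $\phi(s)=s^{1/2}$ on a large compact interval, and consider
\[
 Y(t):=\int\Big(q\,y^{-1/2}\LR{D_y}^{-1}\bar G+u\,\p_y(y^{-1/2}\p_y^{-1}\bar G)\Big)y\,dy .
\]
By \eqref{fv}, $Y=\LR{f_+,G}+O(R^{-1/2})$. Differentiate $Y$ using \eqref{eqZ} and $y^{1/2}\De y^{-1/2}=\p_y^2+1/(4y^2)$. This yields
\[
 \dot Y=R^{1/2}\LR{v_+,(\p_t+i\om(D_y))G}+R^{1/2}\LR{\p_yN_+,G}+O(R^{-3/2}).
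\]
Put $G^*=(R/y)^{1/2}G$ and
\[
 \ti N:=2\LR{D_y}^{-1}\big(\p_y(\ti p_y\ti u)-2\ti p\ti u\big)+\ti p_y^2-\ti u^2 .
\]
Then \eqref{lin} and \eqref{eqG} imply
\EQ{\label{Ydot}
 \dot Y=&-R^{1/2}\LR{v_+,i\mathcal WG}+R^{1/2}\LR{\p_y\ti N,G^*}\\
 &+O\big(R^{-11/10}+R^{-1}\|G\|_\infty\big).}
The error has time integral $O(R^{-1/10})$.

(3) Consider the part of $\ti N$ in which one factor has frequency $\le\mu_0$ and the other is $v_+$. Setting the low frequency to zero in the symbol changes \eqref{Ydot} by $O(\mu_0^{3/2}R^{-1/2})$. With $(q_l,u_l)=P_{\le\mu_0}(\phi_RZ)$, the resulting symbol of $\p_y\ti N$ on $v_+$ is
\[
 i\xi\Big[\frac2{\LR\xi}\Big(-\frac{\xi^2u_l}{2\LR\xi}-\frac{q_l}2-\frac{u_l}{\LR\xi}\Big)-u_l\Big]=-iW[(q_l,u_l)] .
\]
By Lemma \ref{lem:21}(a), $(q_l,u_l)=\phi_R\Pi_{\le\mu_0}Z+O_{L^\infty}(\mu_0^{-1/2}R^{-3/2})$. Moreover, on $y\sim R$ and $\xi\sim1$, the operator $\mathcal W$ is symmetric up to $O(R^{-11/10})$. So this part cancels the first term of \eqref{Ydot}, up to $O(R^{-11/10})$.

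(4) On each remaining block apply \eqref{normal}, where $\overline{G^*}$ carries the sign $+$. These blocks have $\mu\lec1\lec\nu$. By Lemma \ref{lem:res} and (N), the divided symbol is $O_0((\mu+\mu_0)^{-1}\nu^{-2})$.

We use \eqref{NF}, $h\lec R^{-1/2}$ and Bernstein's inequality. In the terms with $\p_yN_\pm$, that factor is placed in $L^1$ and the other two in $L^\infty$. In every case the sum over blocks is $O(\mu_0^{-1/2})=O(R^{1/5})$. Including the prefactor $R^{1/2}$, we obtain the following bounds:
\begin{align*}
 \text{boundary terms and }F_\pm:&\quad R^{1/5}R^{-1/2},\\
 \p_yN_\pm:&\quad R^{1/5}R^{-1}\int_I\|G\|_\infty\,dt,\\
 (\p_t+i\om(D_y))G^*:&\quad R^{1/5}R^{-1/2}\int_I\big(R^{-1/2}\|G\|_\infty+R^{-1}\big)\,dt .
\end{align*}
All of them are $O(R^{-1/20})$ by \eqref{Gbd}.
\end{proof}

\section{Proof of Theorem \ref{thm}}

The symmetry $\psi(t)\mapsto\bar\psi(-t)$ replaces $U(t)$ by $\bar U(-t)$ and exchanges $f_+$ with $f_-$. So it suffices to consider $t\to+\infty$.

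First we exclude incoming waves and very distant waves. Let $B=B(D_y)$ have a real symbol in $C_c^\infty(0,\infty)$, and let $C_1$ be large depending on $B$. We claim that
\EQ{\label{Enss}
 \|Bf_+(T)\|_{L^2(y\ge C_1T)}+\|Bf_-(T)\|_{L^2(y\ge T/4)}\to0\qquad(T\to\infty).}
For $R\ge C_1T$, take the free wave with $g(T)=e^{i\Theta(R,D_y)}B\varphi$, where $\varphi$ is a unit vector of $L^2(R,2R)$. By non-stationary phase, \eqref{conc} holds on $[0,T]$. Lemma \ref{lem:pair} and duality give
\[
 \|Bf_+(T)\|_{L^2(R,2R)}\lec\|f_+(0)\|_{L^2(y\sim R)}+o(1)\|f_+(T)\|_{L^2(y\sim R)}+R^{-1/20}.
\]
Square summation over $R=2^jC_1T$ proves the claim for $f_+$. For $f_-$, apply the same argument to $\bar\psi(-t)$ on $[-T,0]$. The test wave now starts in $(R,2R)$ and moves outward, so every $R\ge T/4$ is allowed.

Next, by \eqref{M2} there is a sequence $T\to\infty$ along which $\int_{r\le T/2}e(T)\,dx\to0$. Along it $f_0(T)\to0$ in $L^2$, and so does $(1-\chi_*)f_\pm(T)$, where $\chi_*=\chi(6y/T)$.

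The frequencies of $\chi_*f_\pm(T)$ do not escape to zero, by \eqref{fv} and Lemmas \ref{lem:21}(b) and \ref{lem:low}. Nor do they escape to infinity. Indeed $\chi_*a_1$ is bounded in $H^1(\R)$, and $a_2+ia_3=y^{1/2}\psi_r\bar\psi/|\psi|$. Replacing $\na\psi$ here by $\Pi_{\le K}\na\psi$ makes a uniformly small error in $L^2$, by Lemma \ref{lem:high}. After multiplication by $\chi_*$, the result has norm $O(K)$ in $H^1(\R)$.

Given $\delta>0$, we can therefore choose $B$ such that $\|f_\pm(T)-2\re B^2f_\pm(T)\|_2^2\le\delta$ for all large $T$ in the sequence. Put
\[
 g_T=B1_{[T/4,C_1T]}Bf_+(T),\qquad g(t)=e^{-i(t-T)\om(D_y)+i\Theta(T,D_y)}g_T,
\]
and
\[
 d(t):=\|f_+(t)-2\re(e^{-i\Theta(t,D_y)}g(t))\|_2^2+\|f_-(t)\|_2^2+\|f_0(t)\|_2^2 .
\]
By \eqref{Enss}, $d(T)\lec\delta$ for large $T$ in the sequence. Since $g$ has positive frequencies, \eqref{split} gives
\[
 d(t)=E/\pi+2\|g_T\|_2^2-4\re\LR{f_+(t),e^{-i\Theta(t,D_y)}g(t)}.
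\]

The wave $g$ satisfies \eqref{conc} on $[R,2R]$ for every $R=2^jT$, $j\ge0$, with uniform constants. Apply Lemma \ref{lem:pair} on these intervals, and join them by the second estimate in \eqref{GR}. The errors sum to $O(T^{-1/20})$. At the two endpoints use the first estimate in \eqref{GR}, and the fact that $\Theta(t,\xi)-\Theta(R,\xi)=o(1)$ for $t\sim R$, by Cauchy--Schwarz. We obtain
\[
 \sup_{t\ge T}d(t)\le d(T)+o(1)\lec\delta .
\]
As $\delta$ is arbitrary, the positive frequency part of $e^{it\om(D_y)+i\Theta(t,D_y)}f_+(t)$ is Cauchy in $L^2$. Let $g_\infty$ be its limit and $g^L(t)=e^{-it\om(D_y)-i\Theta(t,D_y)}g_\infty$. Then $2\pi\|g_\infty\|_2^2=E$, and
\EQ{\label{asym}
 (a_1,a_2,a_3)(t)=\big(\sqrt2\LR{D_y}^{-1},\ \p_y\LR{D_y}^{-1},\ 1\big)\re g^L(t)+o_{L^2}(1).}

To return to the plane, define the radial function $U_+$ by
\[
 \hat U_+(\xi)=(2\pi/|\xi|)^{1/2}e^{i\pi/4}\hat g_\infty(|\xi|),
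\]
so that $\|U_+\|_2^2=E$. Let $U^L=e^{-itH-i\Theta(t,D)}U_+$. The right side of \eqref{asym} equals
\[
 y^{1/2}\big(\sqrt2\LR D^{-1}\re U^L,\ \p_r\LR D^{-1}\re U^L,\ \p_rD^{-1}\im U^L\big)+o_{L^2}(1).
\]
By density, it suffices to check this for $\hat g_\infty\in C_c^\infty(0,\infty)$. Then both expressions are negligible outside $y\sim t$ by non-stationary phase, and so is the part $j_{l,-}$ of \eqref{Bessel}. For $y\sim t$ use $j_{l,+}(z)=(2\pi z)^{-1/2}e^{-i(2l+1)\pi/4}+O(z^{-3/2})$.

In particular, the energy on bounded sets tends to zero. Together with $|n|\lec r^{-1/2}$, this gives $n/2-(|\psi|-1)\to0$ in $L^2$. Hence $\|U-U^L\|_2\to0$, which is (a).

For (b) we may assume $E>0$. Let $I(t)\in\R^2$ be the pair of integrals in \eqref{Theta}. Its first component is the increment of the phase of $\psi_0$, so the condition in (b) means that $I(t)$ converges. If it does, then $e^{itH}U(t)$ converges by (a).

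If it does not, then by continuity there are $t_j,t_j'\to\infty$ with $I(t_j)-I(t_j')\to(c_1,c_2)\ne0$. Convergence of $e^{itH}U(t)$ would force $c_1\alpha+c_2\beta\in2\pi\mathbb Z$ almost everywhere on the set where $\hat U_+\ne0$. That set has positive measure, so the analytic function $c_1\alpha+c_2\beta$ would be constant on $\R$. This is impossible, since $\alpha$ is odd and nonzero while $\beta$ is even and not constant. This completes the proof of Theorem \ref{thm}. \qed

\end{document}
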